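\documentclass[a4paper,12pt]{article}
\usepackage[T1]{fontenc}
\usepackage[utf8]{inputenc}
\usepackage[margin=2.5cm]{geometry}
\usepackage{amsmath,amsthm,amssymb}

\def\leq{\leqslant}
\def\geq{\geqslant}
\newcommand\C{\mathbb C}
\renewcommand\P{\mathbb P}
\renewcommand\O{\mathcal O}
\newcommand\M{\mathcal M}
\newcommand\N{\mathcal N}
\newcommand\Mb{\overline M}
\newcommand\g{\mathfrak g}
\newcommand\git{/\!\!/}
\newcommand\ext{{\textstyle\bigwedge}}
\DeclareMathOperator\Pf{Pf}
\DeclareMathOperator\Sym{Sym}
\DeclareMathOperator\Hom{Hom}
\DeclareMathOperator\End{End}
\DeclareMathOperator\Ext{Ext}
\DeclareMathOperator\Tr{Tr}
\DeclareMathOperator\Bun{Bun}
\DeclareMathOperator\Vdm{Vdm}
\DeclareMathOperator\dlog{dlog}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{defn}[thm]{Definition}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
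\theoremstyle{remark}
\newtheorem*{rem}{Remark}

\title{Strange duality for symplectic bundles\\ on the projective plane}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove a strange duality for the symplectic group on $\P^2$. Theta
functions of level $d$ on the moduli space of $Sp_{2r}$-bundles with
$c_2=n$ are dual to the sections of $\Theta^r(n)$ on the moduli space of
rank two bundles with canonical determinant on plane curves of degree $d$.
The pairing is a Pfaffian, and there is no restriction on $r$, $n$ or $d$.
\end{abstract}

\tableofcontents

\section*{Introduction}

On a curve, strange duality exchanges the rank and the level of nonabelian
theta functions. It was proved for vector bundles by Belkale \cite{Bel1} and
by Marian and Oprea \cite{MO}, and for parabolic bundles by Oudompheng
\cite{Oud}. The symplectic version, conjectured by Beauville \cite{Bea2}, is
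a theorem of Abe \cite{Abe1} and Belkale \cite{Bel2}. Its case
$Sp_{2r}\times Sp_2$, treated in the last section of \cite{Oud}, pairs level
one theta functions for $Sp_{2r}$ with level $r$ theta functions for rank two
bundles with canonical determinant.

On the projective plane, Le Potier conjectured a duality in which the curve
moves in its linear system and the second Chern class becomes a third
parameter. Special cases are due to Danila \cite{Dan}, Abe \cite{Abe2},
G\"ottsche and Yuan \cite{GY} and Yuan \cite{Yuan}, among others. They
concern the linear group, and require either curves of small degree or a
second Chern class near its least value.

This text formulates the symplectic duality on the plane and proves it in all
cases. We show that the locus $H^0(E\otimes F)\neq0$ defines an isomorphism
\[ H^0(\M_n,\mathcal L^d)^\vee\simeq H^0(\N_d,\Theta^r(n)), \]
where $\M_n$ parameterises semistable symplectic bundles $E$ of rank $2r$ with
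$c_2=n$, and $\N_d$ parameterises rank two bundles $F$ with canonical
determinant on plane curves of degree $d$, together with their degenerations
(Theorem \ref{main}). The corresponding theorem on curves is not used.

The proof has two halves. Frobenius splitting of the Uhlenbeck
compactification reduces the statement to its limit as $n\to\infty$. In that
limit, both sides are computed by one sheaf of $\mathfrak{sp}_{2d}$ conformal
blocks on a projective line whose marked points are allowed to collide. The
starting point is a Pfaffian form of the reciprocity of Derksen and Weyman
\cite{DW}, whose relevance to Le Potier's conjecture was shown by Yuan
\cite{Yuan}. Splittings of moduli spaces on surfaces by anticanonical curves
appear in \cite{KT} and \cite{Peng}; we construct ours directly, since we need
its behaviour along the boundary. The second half relies on Teleman's work
\cite{Te1,Te2} and adapts a computation of Fishel, Grojnowski and Teleman
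\cite{FGT}.

\setcounter{section}{-1}
\section{Notations}

The ground field is $\C$. We fix integers $r,d\geq1$, and $n\geq0$ varies. We
put $V=\C^n$, $W=\C^{2d}$, $U=\ext^2W$ and $\g=\mathfrak{sp}(W)$. All standard
symplectic forms are written $\omega$. The plane has coordinates
$x_0,x_1,x_2$ and two marked points $o=(1,0,0)$ and $o'=(0,1,0)$.

A \emph{net} is a triple $A=(A_0,A_1,A_2)$ of symmetric $n\times n$ matrices.
A nonzero vector $x\in\C^3$ is regarded as a net of size one. For a linear
form $\ell=\sum\ell_ix_i$ we put $\Delta_\ell=\det\sum\ell_iA_i$, and
$\Delta_i=\det A_i$. The letter $B$ denotes a triple of skew $2d\times2d$
matrices, and
\[ B(x)=\sum x_iB_i,\qquad e_x=\Pf B(x),\qquad
   A\otimes B=\sum A_i\otimes B_i. \]
Let $R_n=R_{n,d}$ be the space of polynomials with
$f(gAg^T)=(\det g)^{2d}f(A)$, and $R'_n=R'_{n,d}$ the space of polynomials
with $f(hBh^T)=(\det h)^nf(B)$. A net is \emph{semistable} if an element of
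some $R_{n,k}$, $k>0$, does not vanish on it.

A square matrix is \emph{regular} if its minimal and characteristic
polynomials agree. Schur functors are written $S_\lambda$, the Vandermonde
determinant is $\Vdm$, and duals of graded spaces are graded duals.

\section{Description of the strange duality}

\subsection{Symplectic bundles and nets}

Let $\M_n$ be the stack of slope semistable symplectic vector bundles of rank
$2r$ with $c_2=n$ on $\P^2$. We recall its description by monads
\cite{OSS,Ott}. Let $X_n$ be the scheme of triples
$\alpha_i:V\to\C^{2n+2r}$ such that $\alpha(x)=\sum x_i\alpha_i$ has isotropic
image for all $x$. A point of $X_n$ gives a self-dual complex
\[ E_\alpha:\quad V\otimes\O(-1)\longrightarrow\O^{2n+2r}
   \longrightarrow V^\vee\otimes\O(1), \]
and $\M_n$ is an open substack of $[X_n/G_n]$, where
$G_n=GL(V)\times Sp_{2n+2r}$.

The matrix $A_0=\alpha_1^T\omega\alpha_2$ and its cyclic permutations form a
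net. Up to sign, $A_i$ is multiplication by $x_i$ from $H^1(E(-2))=V$ to
$H^1(E(-1))=V^\vee$. So a bundle is trivial on the line $\ell$ if and only if
$\Delta_\ell\neq0$. We write $\mathcal L$ for the line bundle of which the
$\Delta_\ell$ are sections. It is the Donaldson bundle
$\det R\Gamma(E|_\ell(-1))^{-1}$.

By the fundamental theorems of invariant theory, $X_n\git Sp_{2n+2r}$ is the
scheme of nets with
\begin{equation}\label{rank}
\operatorname{rk}\begin{pmatrix}0&A_2&-A_1\\-A_2&0&A_0\\A_1&-A_0&0
\end{pmatrix}\leq2n+2r .
\end{equation}
Where $\Delta_0\neq0$ we can assume $A=(1,Z,S)$. This open part of $[X_n/G_n]$
is the quotient by $O_n\times Sp_{2r}$ of the ADHM scheme
\begin{equation}\label{adhm}
\widehat Y_n^0=\{(Z,S,v):\ Z,S\text{ symmetric},\ v:V\to\C^{2r},\
[Z,S]=v^T\omega v\}.
\end{equation}
There $E_\alpha$ is a bundle unless $v$ kills a common eigenvector of $Z$ and
$S$.

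\subsection{Skew sheaves}

\begin{defn}
A \emph{skew sheaf} of degree $d$ is a pure one-dimensional sheaf $F$ on
$\P^2$ with $c_1(F)=2d$, together with a skew-symmetric isomorphism
$F\to\mathcal Ext^1(F,K_{\P^2})$. The stack of skew sheaves is $\N_d$.
\end{defn}

Signs are chosen so that a rank two bundle on a smooth curve $C$ of degree
$d$, with an isomorphism $\det F\simeq K_C$, is a skew sheaf. We have
$\chi(F)=0$, so $\Theta=\det R\Gamma(F)^{-1}$ has a canonical section
$\theta$. The open substack $\N_d^\theta=\{\theta\neq0\}$ consists of the
cokernels of the injective maps $B(x):\O(-2)^{2d}\to\O(-1)^{2d}$, modulo
$GL_{2d}$ \cite{Bea1}.

Let $\N_d^x$ be the open substack where the support avoids the point $x$.
Projection from $o$ identifies $\P^2\setminus o$ with the total space of
$\O_{\P^1}(1)$. By duality for finite maps, the direct image $G$ of $F(1)$ is
a symplectic bundle of rank $2d$. So $\N_d^o$ is the stack of pairs
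$(G,\varphi)$ with $\varphi\in H^0(\P^1,\ext^2G(1))$. It lies over the stack
$\Bun$ of $Sp(W)$-bundles on $\P^1$, and $\Theta$ comes from the level one
bundle on $\Bun$, which we also call $\Theta$. The locus $\theta\neq0$ is that
of trivial $G$. On it we can take $B_0=\omega$ and $\varphi=B_1+zB_2$, where
$z=x_2/x_1$. Let $\mathcal K$ be the complex $R\Gamma(\P^1,\ext^2G(1))$ on
$\Bun$.

\begin{prop}\label{higgs}
The stack $\N_d$ is normal and irreducible. The direct image of
$\O_{\N_d^o}$ on $\Bun$ is the derived symmetric algebra
$\bigoplus_j\Sym^j(\mathcal K^\vee)$. If $d\geq3$, the unstable sheaves have
codimension at least two in $\N_d$.
\end{prop}

\begin{proof}
Locally write $\mathcal K=[K^0\to K^1]$ with $K^i$ locally free. Then $\N_d^o$
is the zero scheme of a section of $K^1$ on the total space of $K^0$. Over
$G=\bigoplus(\O(a_i)\oplus\O(-a_i))$, with $a_1\geq\dots\geq a_d\geq0$, its
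dimension falls short of the expected one by
\[ h^1(\Sym^2G)-h^1(\ext^2G(1))\geq h^1(\Sym^2G)-h^1(\ext^2G)
   =\sum_{a_i>0}(2a_i-1). \]
So it is an irreducible local complete intersection and the Koszul complex is
a resolution. This gives the second assertion. Only the strata $a=0$ and
$a=(1,0,\dots,0)$ can have codimension less than two. The stack is smooth
along them, because $H^1(\ext^2G(1))=0$ there. Hence it is normal.

Sheaves with $h^0(F)=0$ are semistable. The stratum $a=(1,0,\dots,0)$, where
$h^0(F)=1$, is irreducible. For $d\geq3$ it contains the general extension
$0\to\O_C\to F\to K_C\to0$ on a smooth curve. This $F$ is semistable: a
destabilising line subbundle would have a section, and would then be $\O_C$.
\end{proof}

The Fitting support of a skew sheaf is twice a curve of degree $d$, whose
equation on $\N_d^\theta$ is $\Pf B(x)$. This gives a morphism
$\pi:\N_d\to|\O_{\P^2}(d)|$. We put
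\[ \Theta^r(n)=\Theta^r\otimes\pi^*\O(n),\qquad
   T_n=H^0(\N_d,\Theta^r(n)),\qquad P_n=H^0(\M_n,\mathcal L^d). \]
The section $e_x$ of $\pi^*\O(1)$ is invertible exactly on $\N_d^x$. The
triples with $\Pf B(x)\equiv0$ have codimension at least two, so
$H^0(\N_d^\theta,\pi^*\O(n))=R'_n$. Division by $\theta^r$ therefore gives an
inclusion $T_n\subset R'_n$.

\subsection{The Pfaffian pairing}

The next statement is the Pfaffian form of the reciprocity of \cite{DW}. The
fact that Pfaffians span such spaces is known \cite{Ara}.

\begin{prop}\label{recip}
The tensor $\Pf(A\otimes B)\in R_n\otimes R'_n$ is nondegenerate.
\end{prop}

\begin{proof}
The Pfaffian is the top component of $\prod_i\exp(A_i\otimes B_i)$ in
$\ext(V\otimes W)=\bigoplus S_\lambda V\otimes S_{\lambda^T}W$. The polynomial
rings on symmetric and on skew matrices are multiplicity free. Their
components are indexed by diagrams with even rows and with even columns
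respectively. Hence
\[ \exp(A_i\otimes B_i)=\sum a_\lambda(A_i)\otimes b_\lambda(B_i), \]
where $\lambda$ has even rows and lies in the $n\times2d$ rectangle, and
$a_\lambda,b_\lambda$ are the unique covariants of their types. No term is
zero. Indeed, for $(A_i,B_i)=(1,\omega)$ the coefficient of the highest weight
vector is the sub-Pfaffian on the boxes of $\lambda$, which is $\pm1$.

Thus $R_n$ is the sum, over triples of such diagrams, of the spaces
$\Hom_{GL(V)}(S_\lambda V\otimes S_\mu V\otimes S_\nu V,\det^{2d})$, and $R'_n$
is the sum of the spaces
$\Hom_{GL(W)}(S_{\lambda^T}W\otimes S_{\mu^T}W\otimes S_{\nu^T}W,\det^n)$. The
Pfaffian is block diagonal, and its blocks are given by exterior
multiplication. Now multiplication
$\ext(V\otimes W^{\oplus3})\to\ext(V\otimes W)$ is induced by the sum map
$W^{\oplus3}\to W$. On the $(\det V)^{2d}$-isotypic part it is the induced map
$S_{(n^{2d})}(W^{\oplus3})\to S_{(n^{2d})}W$. By Schur--Weyl duality and
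Frobenius reciprocity, this map identifies the multiplicity space of
$S_{\lambda^T}\boxtimes S_{\mu^T}\boxtimes S_{\nu^T}$ with the second $\Hom$
space. That multiplicity space is dual to the first one.
\end{proof}

Since $\Pf((A\oplus x)\otimes B)=e_x\Pf(A\otimes B)$, the map
\[ \iota_x^*:R_{n+1}\to R_n,\qquad (\iota_x^*f)(A)=f(A\oplus x), \]
is the transpose of multiplication by $e_x$. In particular it is surjective.

\section{The Uhlenbeck compactification}

\subsection{A degeneracy locus in the Lagrangian Grassmannian}

For a symmetric matrix $Z$, define a skew form on $V\oplus V=V\otimes\C^2$ by
\[ \omega_Z((\xi,\eta),(\xi',\eta'))=\xi^TZ\eta'-\eta^TZ\xi'. \]
Let $LG$ be the Grassmannian of Lagrangians $\Lambda$ for $\omega_1$. Its
\emph{first chart} consists of the graphs $\eta=S\xi$, and its \emph{second
chart} of the graphs $\xi=S'\eta$. We put
\[ \widehat Y_n=\{(Z,\Lambda,v):\ v:\Lambda\to\C^{2r},\
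   \omega_Z|_\Lambda=v^*\omega\},\qquad Y_n=\widehat Y_n\git Sp_{2r}. \]
Thus $Y_n$ is the Pfaffian scheme where $\omega_Z|_\Lambda$ has rank at most
$2r$. Over the first chart, $\widehat Y_n$ is the scheme \eqref{adhm}, which
was studied by Choy \cite{Choy}.

\begin{prop}\label{local}
The scheme $\widehat Y_n$ is irreducible and normal, and has the expected
codimension $\binom n2$. The part outside the two charts has codimension at
least two. In $\widehat Y_n^0$, the locus where $Z$ is regular is an affine
bundle over the space of pairs $(Z,v)$, and its complement has codimension at
least two.
\end{prop}

\begin{proof}
We first treat the same scheme with $r=0$. Regard $\Lambda$, with its two maps
to $V$, as a Kronecker module. The equation says that
$Z\in\End\Lambda\subset\End V$. The algebra $\End\Lambda$ is stable under
transposition. Its symmetric part is the fibre over $\Lambda$, and its skew
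part is the Lie algebra of the stabiliser in $O_n$. So the preimage of the
orbit $O_n\Lambda$ has dimension $\binom n2+\tau$, where $\tau$ is the trace
of transposition on $\End\Lambda$. Isomorphic modules lie in one orbit: an
isomorphism $g$ can be corrected by a square root of $g^Tg$ which is a
polynomial in $g^Tg$.

The algebra $\End\Lambda$ is also the space of bilinear forms $\beta$ on $V$
such that $\beta\otimes\omega$ vanishes on $\Lambda\times\Lambda$. Hence
$\tau$ is additive over the indecomposable summands of $\Lambda$. By
Kronecker's classification and $\Lambda=\Lambda^\perp$, these are Jordan
blocks of dimension $(m,m)$ and a number $h$ of pairs of blocks of dimensions
$(k,k+1)$ and $(k+2,k+1)$. The spaces of forms on them have dimensions $m$,
$2k+1$ and $0$. So $\tau\leq n-h$. The parameters of an isomorphism type are
the $e\leq n-2h$ distinct eigenvalues of its Jordan blocks. The expected
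dimension is $\binom n2+2n$, so the corresponding stratum has codimension at
least $h+n-e$.

The scheme is therefore a local complete intersection. In codimension at most
one we have $h=0$ and $e\geq n-1$. Using $SL_2$ we may then assume that
$\Lambda$ is the graph of $S$. Either $S$ or the general $Z$ commuting with it
is regular, and then the equation $[Z,S]=0$ is submersive. This proves
normality. The same count gives codimension at least two over two closed
subsets of $LG$: the set where $h>0$ or $e\leq n-2$, and the complement of the
two charts.

Now consider the family $\omega_Z|_\Lambda=t\,v^*\omega$ over the $t$-line. Its
fibre at $0$ is a vector bundle over the previous scheme. The action of
weights $3,1,1$ on $Z,v,t$ contracts the family into this fibre. By
semicontinuity of dimension and openness of normality in flat families, all
the statements above hold for $t=1$. The scheme $\widehat Y_n$ is a cone over
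$LG$, so it is connected and hence irreducible.

If $Z$ is regular, $S\mapsto[Z,S]$ maps onto the skew matrices, which gives
the affine bundle. By the symmetry between $S$ and $Z$, the locus where $Z$
has at most $n-2$ eigenvalues has codimension at least two. There remains the
case of a semisimple $Z$ with one double eigenvalue. This imposes two
conditions on $Z$ and one on $v$, and leaves one more parameter in $S$. So its
codimension is two.
\end{proof}

\subsection{Normality}

Let $X_n^{ss}\subset X_n$ be the locus where the net is semistable. The
Uhlenbeck compactification is the projective scheme
$\Mb_n=X_n^{ss}\git G_n$. It is the closed subscheme defined by \eqref{rank}
in the quotient of the space of nets.

\begin{prop}\label{uhl}
The scheme $\Mb_n$ is a normal variety, in which $\Delta_0=\Delta_1=0$ has
codimension at least two. The bundle $\mathcal L$ descends to an ample line
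bundle, and $H^0(\Mb_n,\mathcal L^k)=H^0(\M_n,\mathcal L^k)$ for all
$k\geq0$. If $n\leq2r+1$, then $P_n=R_n$.
\end{prop}

\begin{proof}
By Proposition \ref{recip}, a net is semistable exactly when $A\otimes B$ is
invertible for some $B$ of some size. Let $\alpha\in X_n^{ss}$, and suppose
that $\alpha(x)u=0$ with $x,u\neq0$. The $A_iu$ are not all zero, so $u$
generates a subcomplex isomorphic to the Koszul complex
$K_x\simeq\O_x[-1]$. As $\End K_x=\C$, it is nondegenerate or isotropic. In
the first case it splits off. In the second, the filtration
$K_x\subset K_x^\perp$ defines a one-parameter subgroup on which $\det V$ is
trivial, and $K_x\oplus K_x^\vee$ splits off in the limit. So every orbit
closure in $X_n^{ss}$ contains a point with an orthogonal decomposition
\[ E_\alpha=E_0\oplus\bigoplus_xV_x\otimes K_x, \]
where $E_0$ is a vector bundle. For general $B$, the cokernel $F$ is a bundle
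on a smooth curve and $R\Gamma(E_0\otimes F)=0$. So $E_0$ is semistable on
that curve, hence slope semistable.

We show that $X_n$ is normal at such a point, and that the common zeros of all
the $\Delta_\ell$ have codimension at least two there. Both properties are
open and invariant, so they will hold on all of $X_n^{ss}$.

The cokernel of the differential of the equations of $X_n$ is the part of
$\Ext^2(E_\alpha,E_\alpha)$ compatible with the form, and their Hessian is the
Yoneda square. The groups $\Ext^2(E_0,E_0)$, $\Ext^2(E_0,K_x)$ and
$\Ext^2(K_x,E_0)$ vanish. So the cokernel is $\bigoplus\ext^2V_x$. The tangent
space modulo the orbit is
\[ H^1(\Sym^2E_0)\oplus\bigoplus_x
   \bigl(\Sym^2V_x\otimes\C^2\oplus V_x\otimes E_0|_x\bigr). \]
The $x$-component of the Yoneda square involves only the $x$-summand and is
local near $x$. It is therefore the same as for trivial $E_0$, where it is the
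equation \eqref{adhm}. These quadrics form a regular sequence by Proposition
\ref{local}. Hence the tangent cone is the product of an affine space and the
varieties $\widehat Y^0_{\dim V_x}$. It is normal, and so is $X_n$ at
$\alpha$.

Choose two lines $\ell,\ell'$ avoiding the points $x$. Near $\alpha$, the
functions $\Delta_\ell$ and $\Delta_{\ell'}$ come, up to units, from nonzero
functions on the versal deformation spaces of $E_0|_\ell$ and $E_0|_{\ell'}$.
Since $H^2(\Sym^2E_0(-2))=0$, the linear factor $H^1(\Sym^2E_0)$ maps onto the
product of their tangent spaces. So the initial forms of $\Delta_\ell$ and
$\Delta_{\ell'}$ are a regular sequence on the tangent cone, as required.

The charts $\Delta_\ell\neq0$ thus cover $X_n^{ss}$ up to codimension two.
Proposition \ref{local} now shows that $X_n^{ss}$ is irreducible. It also
gives codimension at least two to the locus where $E_\alpha$ is not a bundle,
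and to the locus $\Delta_0=\Delta_1=0$, which in a general chart reads
$\det Z=\det S=0$. Every prime divisor of the normal quotient $\Mb_n$ is
dominated by a divisor of $X_n^{ss}$, because it is Cartier at its generic
point. This proves the first assertion.

The stack $\M_n$ is smooth, and by the same vanishing of $H^2$ the locus
$\Delta_0=\Delta_1=0$ has codimension at least two in it. So $\M_n$ and
$[X_n^{ss}/G_n]$ agree up to codimension two and have the same sections. If a
semisimple $g$ fixes a semistable net, the invertibility of $A\otimes B$
forces inverse eigenvalues of $g$ to have equal multiplicities. So
$\det g=\pm1$ and $\mathcal L$ descends. Finally, for $n\leq2r+1$ condition
\eqref{rank} holds for all nets, and the unstable nets have codimension at
least two.
\end{proof}

\section{Changing the second Chern class}

Adding a point to a net adds $2$ to the rank in \eqref{rank}. Since
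$\iota_x^*$ is onto, $A\mapsto A\oplus x$ defines a closed embedding
$\iota_x:\Mb_n\to\Mb_{n+1}$. We show that sections extend from its image.

\subsection{A logarithmic volume form}

Put $\rho=\min(r,\lfloor n/2\rfloor)$. A general point of $\Mb_n$ is a net
$(1,Z,S)$ in spin Calogero--Moser form:
\begin{equation}\label{cm}
Z=\operatorname{diag}(z_a),\qquad S_{aa}=s_a,\qquad
S_{ab}=\frac{\kappa_{ab}}{z_a-z_b},\qquad \kappa_{ab}=\omega(v_a,v_b),
\end{equation}
with $v_a\in\C^{2\rho}$. The data $(z,s,\kappa)$ are unique up to signed
permutations. Let $dv/dg$ be the quotient of the standard volume form in the
$v_a$ by the invariant volume form of $Sp_{2\rho}$. We ignore nonzero constant
factors. By $GL_n$-homogeneity, $dv/dg$ equals $d\kappa$ when $n=2\rho+1$, and
$\Pf(\kappa)\,d\kappa$ when $n=2\rho$.

Let $M=ZS$ and $c=\det M$. Since $M-M^T=\kappa$ has rank $2\rho$, we can write
\[ \det(M-tM^T)=(1-t)^{n-2\rho}\,t^\rho\,\chi(t+t^{-1}),\qquad
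   \chi(m)=c\prod_{i=1}^\rho(m-m_i). \]
Write $m_i=t_i+t_i^{-1}$, and set
\[ J=\Vdm(m_1,\dots,m_\rho)\prod_i(t_i-t_i^{-1}),\qquad
   \Omega_n=\frac{dz\,ds\,(dv/dg)}{c^{\rho+1}J}. \]
The next proof shows that $J\neq0$. So $\Omega_n$ is a rational volume form on
a finite cover of $\Mb_n$, whose square is defined on $\Mb_n$.

\begin{lemma}\label{residue}
For $n\geq1$, the form $\Omega_n$ has a simple pole along a divisorial
valuation with centre $\iota_o(\Mb_{n-1})$. Its residue is the product of
$\Omega_{n-1}$ and of forms $\dlog f$.
\end{lemma}

\begin{proof}
Primes refer to the net formed by the first $n-1$ indices. By induction the
$m_i'$ are algebraically independent. Put $z=z_n$, $s=s_n$ and
$w=(\kappa_{an})_{a<n}$. There are two cases. If $\rho=\rho'$, then $w$ ranges
over the image of $\kappa'$. If $\rho=\rho'+1$, then $n=2\rho$ and $w$ is
arbitrary. We use the valuation given by the order of vanishing in $(z,s,w)$,
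and keep only leading terms.

The last column of $M-tM^T$ is then $w$, the last row is $-tw^T$, and the
corner is $(1-t)zs$. So $c=c'zs$ and
\begin{equation}\label{schur}
\frac{\det(M-tM^T)}{(1-t)\det(M'-tM'^T)}
=zs+\frac t{1-t}\,w^T(M'-tM'^T)^{-1}w .
\end{equation}
After a finite extension of the primed function field, write $M'=gM_0g^T$.
Here $M_0$ is the sum of an identity matrix and of the blocks
$\left(\begin{smallmatrix}0&a_i\\b_i&0\end{smallmatrix}\right)$, with
$a_i-b_i=1$ and $a_i/b_i=t_i'$. Let $w_{\pm i}$ be the coordinates of
$g^{-1}w$ on these blocks. In the first case the other coordinates vanish. In
the second there is one more, $w_0$.

With $m=t+t^{-1}$, equation \eqref{schur} becomes
\[ zs\prod_{i=1}^\rho\frac{m-m_i}{m-\mu_i}
   =zs+\sum_{i=1}^\rho\frac{q_i}{m-\mu_i}. \]
Here $\mu_i=m_i'$ and $q_i=(t_i'-1/t_i')w_iw_{-i}$ for $i\leq\rho'$. In the
second case, $\mu_\rho=2$ and $q_\rho=w_0^2$. So the $m_i$ are algebraically
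independent. For fixed $z$, $s$ and primed variables,
\[ dq=\pm(zs)^\rho\,\frac{\Vdm(m_i)}{\Vdm(\mu_i)}\,dm_1\cdots dm_\rho . \]
Put $\Xi=\prod_{1\leq i\leq\rho'}\dlog w_i\prod_{1\leq i\leq\rho}\dlog t_i$.

In the first case the $w_{\pm i}$ are symplectic coordinates of $v_n$. So
$dv/dg$ is the product of $dv'/dg'$ and
\[ dv_n=(zs)^\rho(J/J')\,\Xi. \]
In the second case $a_ib_i=1/(m_i'-2)$ gives $(\det g)^2=\chi'(2)$, and
$\Vdm(\mu_i)=\pm\Vdm(m_i')\chi'(2)/c'$. So $dv/dg$ is the product of
$dv'/dg'=d\kappa'$ and
\[ \Pf(\kappa)\,dw=\chi'(2)\,w_0\,dw_0\prod dw_i\,dw_{-i}
   =c'(zs)^\rho(J/J')\,\Xi. \]
In both cases the leading term of $\Omega_n$ is
$\Omega_{n-1}\wedge\dlog z\wedge\dlog s\wedge\Xi$.
\end{proof}

\begin{lemma}\label{regular}
Let $n\geq2r+1$. Up to a scalar, $\Omega_n^2$ is invariant under the exchange
of $A_0$ and $A_1$. Its inverse is regular on the smooth locus of $\Mb_n$.
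\end{lemma}

\begin{proof}
The exchange replaces $(z_a,s_a,v_a)$ by
$(z_a^{-1},z_a^{-1}s_a,\sqrt{-1}\,z_a^{-3/2}v_a)$. It multiplies the numerator
of $\Omega_n$ by $\pm(\det Z)^{-3r-3}$ and $c$ by $(\det Z)^{-3}$. It replaces
$M$ by a matrix congruent to $M^T$, so it fixes the $m_i$. This proves the
invariance.

By Proposition \ref{uhl} it now suffices to look at divisors in the chart
$\Delta_0\neq0$. There $c^{2r}J^2=\pm\chi(2)\chi(-2)\operatorname{disc}\chi$
is a regular function. The smooth locus of the complete intersection
$\widehat Y_n^0$ has a nowhere vanishing volume form. Contracting it with a
basis of the Lie algebra of $O_n\times Sp_{2r}$ gives the pull-back of
$dz\,ds\,(dv/dg)$: the Vandermonde factor from $dZ$ cancels the one from the
equation.

At the generic point of a divisor of $\widehat Y_n^0$, the matrix $Z$ is
regular and $v$ is onto, by Proposition \ref{local} and $n\geq2r+1$. The
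stabiliser is then finite, so the contracted form does not vanish. Every
divisor of the chart is dominated by such a divisor. Hence
$dz\,ds\,(dv/dg)$ has no zero along it.
\end{proof}

\subsection{Frobenius splitting}

We use the following facts \cite[\S\S1.2, 1.3, 1.6]{BK}. In a Frobenius split
projective variety, unions and intersections of compatibly split subschemes
are compatibly split, hence reduced. If $I$ is the ideal of such a subscheme,
possibly empty, and $L$ is ample, then $H^i(I\otimes L)=0$ for $i>0$.
Reducedness and vanishing pass to characteristic zero if they hold for almost
all reductions.

\begin{prop}\label{split}
Let $n\geq2r+1$. Then $H^i(\Mb_n,\mathcal L^d)=0$ for $i>0$, the map
$\iota_o^*:P_{n+1}\to P_n$ is onto, and the sequence
\[ P_{n+2}\xrightarrow{(\iota_o^*,\,\iota_{o'}^*)}P_{n+1}\oplus P_{n+1}
   \xrightarrow{(\iota_{o'}^*,\,-\iota_o^*)}P_n \]
is exact.
\end{prop}

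\begin{proof}
Reduce the data of the two lemmas to a large characteristic $p$, and let
$\mathrm C$ be the Cartier operator. It commutes with separable extensions,
with residues, and with multiplication by forms $\dlog f$. Since $\Omega_0=1$,
Lemma \ref{residue} gives $\mathrm C(\Omega_n)\neq0$ by induction.

The operator $\psi(f)=\mathrm C(f\Omega_n)/\Omega_n$ corresponds to the
section $\Omega_n^{1-p}$ of $K^{1-p}$. By Lemma \ref{regular} and normality,
it preserves $\O_{\Mb_n}$. Thus $\psi(1)$ is a nonzero constant, and a
multiple of $\psi$ is a Frobenius splitting. If $f$ has positive order for the
valuation of Lemma \ref{residue}, then $f\Omega_n$ is regular there. So is its
Cartier transform, and $\psi(f)$ has positive order. Hence
$\iota_o(\Mb_{n-1})$ is compatibly split. So is $\iota_{o'}(\Mb_{n-1})$, by the
symmetry in Lemma \ref{regular}.

Applying this to $n$ and $n+1$ gives the first two assertions. For $n+2$ it
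shows that the images of $\iota_o$ and $\iota_{o'}$ have reduced intersection,
and that sections extend from their union. It remains to identify this
intersection, as a set, with $\iota_o\iota_{o'}(\Mb_n)$.

Every point of $\Mb_{n+2}$ is represented by a net which is polystable as a
module over the quiver with three parallel arrows. Indeed, a stable submodule
is nondegenerate or isotropic, and we degenerate as in Proposition \ref{uhl}.
By the Jordan--H\"older theorem, the point lies in the image of $\iota_x$
exactly when $x$ is one of its stable summands. Such a summand splits off
orthogonally. So a point of both images has the form $A\oplus o\oplus o'$.
\end{proof}

\section{The limit of large second Chern class}

\subsection{Sections on the degeneracy locus}

Let $\epsilon\in\g$ be a highest root vector. For a $\g[z]$-module $M$ we put
\[ [M]=M\big/\bigl(\g M+(\epsilon z)^{r+1}M\bigr). \]
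For tensor products of evaluation modules, this is the description in
\cite{FSV} of the level $r$ coinvariants on $\P^1$.

Let $\C[Z]$ be the ring of polynomials in a symmetric $n\times n$ matrix. On
$\C[Z]\otimes\ext(V\otimes W)$, let $\xi z^k\in\g[z]$ act by the derivation
$Z^k\otimes\xi$. For the standard basis $\psi_{a\alpha}$ of $V\otimes W$,
define a $\C[Z]$-linear map, zero in odd degrees, by
\[ \Phi(\psi_{a_1\alpha_1}\cdots\psi_{a_{2j}\alpha_{2j}})
   =\Pf\bigl(S_{a_ia_k}\omega_{\alpha_i\alpha_k}\bigr)_{i,k}. \]
We regard sections of the Pl\"ucker bundle $\O(d)$, on $LG$ or on $Y_n$, as
functions on the first chart.

\begin{prop}\label{bott}
For $n\geq2r+2$, the map $\Phi$ induces an isomorphism
\[ \bigl[\C[Z]\otimes\ext(V\otimes W)\bigr]\simeq H^0(Y_n,\O(d)). \]
\end{prop}

\begin{proof}
By Proposition \ref{local}, $Y_n$ has the expected codimension
$\binom{n-2r}2$. So its structure sheaf has the resolution $F_\bullet$ of
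J\'ozefiak, Pragacz and Weyman \cite[\S6.4]{Wey}. Writing $\Lambda$ for the
tautological bundle, we have $F_0=\O$ and $F_1=\ext^{2r+2}\Lambda$, and $F_k$
is a sum of bundles $S_\lambda\Lambda$ with
\[ k=\sum_{\lambda_i\geq i}(\lambda_i-i+1). \]
Put $y_i=d-\lambda_i+i$. By Bott's theorem, $S_\lambda\Lambda(d)$ has
cohomology only if the $|y_i|$ are distinct and nonzero. It then lies in the
degree $q$ equal to the number of pairs $i\leq i'$ with $y_i+y_{i'}<0$. A
negative $y_i$ contributes at most $|y_i|=\lambda_i-i-d$ pairs. Hence $q>0$
implies $q\leq k-d-1\leq k-2$. The hypercohomology spectral sequence gives
\[ H^0(Y_n,\O(d))=\operatorname{coker}
   \bigl(H^0(F_1(d))\to H^0(F_0(d))\bigr). \]

We identify this map. When $d=1$ we have
$F_1(1)=\ext^{n-2r-2}\Lambda^\vee$, and the map to
$\O(1)=\ext^n\Lambda^\vee$ is the product with $\omega_Z^{r+1}$. By the
Borel--Weil theorem, the sections of both bundles on $LG$ are restrictions of
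constant forms. Identify $\ext(V\otimes\C^2)$ with the space of constant forms
on $V\oplus V$, by letting $\psi_{a1}$ act as the product with $d\eta_a$ and
$\psi_{a2}$ as the contraction with $\partial/\partial\xi_a$ on the form
$d\xi_1\cdots d\xi_n$. Up to signs, $\Phi$ becomes the restriction of
$n$-forms to $\Lambda$, and $Z\otimes\epsilon$ becomes the product with
$\omega_Z$. So the image of $H^0(F_1(1))$ is the image of
$\Phi\circ(\epsilon z)^{r+1}$.

In general, split $W$ into $d$ symplectic planes, with $\epsilon$ acting on
the first. Then $\Phi$ is the product of $d$ maps of the previous kind. The
spaces $H^0(LG,F_1(d))$ and $H^0(LG,\O(d))$ are irreducible under $Sp_{2n}$,
so they are spanned by products. Thus $\Phi$ maps onto $H^0(F_0(d))$, and the
image of $H^0(F_1(d))$ is again that of $\Phi\circ(\epsilon z)^{r+1}$.
Finally $\Phi$ is $\g$-invariant, and $\ext(V\otimes W)^\g$ has the same
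dimension as $H^0(LG,\O(d))$ by skew Howe duality for $Sp_{2n}\times Sp_{2d}$
\cite{Howe}. So $\Phi$ identifies the $\g$-coinvariants with $H^0(F_0(d))$.
\end{proof}

By the first fundamental theorem, the $O_n$-invariants of
$\C[Z]\otimes\ext(V\otimes W)$ are generated by the traces $p_k=\Tr Z^k$ and
by the elements $\sum_{a,b}\psi_{a\alpha}(Z^k)_{ab}\psi_{b\beta}$. The latter
are skew in $\alpha,\beta$, and transform under $\g[z]$ as $U[z]$. By the
second fundamental theorem, these generators satisfy no relation of a given
degree when $n$ is large. We put
\[ \Gamma_j=[\Sym^j(U[z])]. \]
Call \emph{stable function of degree $j$} a sequence of $O_n$-invariant
sections $f_n\in H^0(Y_n,\O(d))$, homogeneous of degree $j$ in $S$ and of
bounded degree in $Z$, such that
\[ f_{n+1}(Z\oplus z,S\oplus0)=f_n(Z,S)\qquad\text{for all }z\in\C. \]

\begin{cor}\label{stable}
The map $\Phi$ identifies $\Gamma_j$ with the space of stable functions of
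degree $j$.
\end{cor}

\begin{proof}
For large $n$, Proposition \ref{bott} writes $f_n$ uniquely as an element of
$\Gamma_j\otimes\C[p_1,p_2,\dots]$ of bounded degree. The condition for $z=0$
says that this element does not depend on $n$. The condition for general $z$
says that it is invariant under $p_k\mapsto p_k+z^k$, hence independent of the
$p_k$.
\end{proof}

Restrict $f_n$ to the matrices \eqref{cm}, now with $v_a\in\C^{2r}$. We say
that a component has \emph{type} $(k_1,\dots,k_n)$ if it is multiplied by
$\prod t_a^{2k_a}$ under $S_{ab}\mapsto t_at_bS_{ab}$. The $k_a$ are integers
with sum $j$. The \emph{symbol} of $f$ is the component of $f_j$ of type
$(1,\dots,1)$. If we write
\[ \gamma\in\Sym^j(U[z])=\bigl(U^{\otimes j}[z_1,\dots,z_j]\bigr)^{\mathfrak S_j}, \]
the symbol of $\Phi(\gamma)$ is, up to a fixed constant, the image under
$\Phi$ of $\gamma(z_1,\dots,z_j)\in U^{\otimes j}\subset\ext(\C^j\otimes W)$.

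\begin{lemma}\label{symbol}
A stable function is determined by its symbol.
\end{lemma}

\begin{proof}
Let $f\neq0$. Since $Y_n$ is integral, some component is nonzero. Let $m$ be
the largest number of nonzero entries in the type of a nonzero component. We
must show that $m=j$. If $m<j$, then by stability $f_m$ has a nonzero
component $h$ with all $k_a\geq1$ and $k=k_m\geq2$. Let $\tilde h$ be the sum
of the components of $f_{m+1}$ whose type starts with $k_1,\dots,k_{m-1}$. By
maximality, $\tilde h$ is the sum of two copies of $h$, obtained by deleting
the index $m+1$ or the index $m$.

Take a general point $(Z,S)$ of size $m$, and rotate the last two coordinates
of $(Z\oplus z_m,S\oplus0)$ by a general angle $\vartheta$. The result is a
limit of points \eqref{cm}. Indeed, take $z_{m+1}=z_m-\varepsilon$, replace
$v_m$ by $v_m\cos\vartheta$, and put $v_{m+1}=v_m\sin\vartheta+\varepsilon v'$.
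A suitable $v'$ gives any desired value to $S_{m,m+1}$. The function
$\tilde h$ is invariant under the rotation, so
\[ h=(\cos^{2k}\vartheta+\sin^{2k}\vartheta)\,h. \]
As $k\geq2$, this is a contradiction.
\end{proof}

\subsection{Conformal blocks with colliding points}

Let $\mathbb H$ be the integrable vacuum module of level $r$. A
$Sp(W)[[z]]$-module $M$ defines a sheaf on $\Bun$, and Borel--Weil--Bott
theory \cite{Te2,FGT} gives
\begin{equation}\label{bwb}
H^q(\Bun,\Theta^r\otimes M)=H^q(\g[z],\g;\mathbb H\otimes M).
\end{equation}
The $\g[z]$-module $\mathbb H^\vee$ is generated by a $\g$-invariant vector,
with the sole relation that $(\epsilon z)^{r+1}$ kills it. This vector is
evaluation at the trivial bundle. So for $M=\Sym^j(U[z]^\vee)$ the group $H^0$
is $\Gamma_j^\vee$.

\begin{lemma}\label{laplace}
For $M=\Sym^j(U[z]^\vee)$, the groups \eqref{bwb} vanish when $q>0$.
\end{lemma}

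\begin{proof}
Choose a Hermitian basis $\xi_a$ of $\g$, orthonormal for $\Tr_W$. On a
negatively graded Hermitian $\g[z]$-module, let $\xi_a(m)$ be the action of
$\xi_az^m$, and $\xi_a(-m)$ its adjoint. Nakano's identity
(\cite[Proposition 2.4.7]{Te1}, in the form given in \cite[\S3]{FGT}) says
that the Laplacian on relative $q$-cochains is $\square+(2d+2)q+\mathsf T$.
Here $\square\geq0$ and
\[ \mathsf T=\sum_{a,b}\sum_{m,k>0}\frac1{\sqrt{mk}}
   \bigl([\xi_a(m),\xi_b(-k)]-[\xi_a,\xi_b](m-k)\bigr)\,
   \varepsilon_{am}\varepsilon_{bk}^*, \]
where $\varepsilon_{am}$ is the exterior product with the unit cochain dual to
$\xi_az^m$. The operator $\mathsf T$ is additive for tensor products, and
equals $rq$ for $\mathbb H$.

Give $U[z]^\vee=U[z^{-1}]$ the metric for which the powers of $z$ are
orthonormal. On it, the expression in parentheses is
$\xi_b\xi_a\otimes\sum_lE_l$. Here $1\leq l\leq\min(m,k)$, and $E_l$ sends
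$z^{l-m}$ to $z^{l-k}$ and kills the other powers. For $u$ in an orthonormal
basis of $U$ and $1\leq l\leq m$, let $\partial^{ul}_{am}$ be the contraction
with $m^{-1/2}(\xi_au)z^{l-m}$ on the symmetric algebra. Then
\[ \mathsf T=\sum(\partial^{ul}_{bk})^*\partial^{ul}_{am}\,
   \varepsilon_{am}\varepsilon_{bk}^*,\qquad
   \sum_{u,l}[\partial^{ul}_{am},(\partial^{ul}_{bk})^*]
   =\delta_{mk}\Tr_U(\xi_a\xi_b)=(2d-2)\delta_{mk}\delta_{ab}. \]
With $D_{ul}=\sum_{a,m}\partial^{ul}_{am}\varepsilon_{am}$, we get
$\mathsf T=\sum D_{ul}D_{ul}^*-(2d-2)q$. So the Laplacian for
$\mathbb H\otimes M$ is at least $(r+4)q$. The graded pieces of the complex
are finite-dimensional, and the lemma follows.
\end{proof}

Let $T^{(j)}$ be the part of $H^0(\N_d^o,\Theta^r)$ of degree $j$ in
$\varphi$. It is a space of polynomials in $B_1,B_2$, so there is a surjection
$\Sym^j(U\oplus Uz)\to T^{(j)\vee}$. Let
$\varpi:(\P^1)^j\to\Sym^j\P^1$ be the quotient map, and put
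\[ \mathcal E=\bigl(\varpi_*(U^{\otimes j}\otimes\O(1,\dots,1))\bigr)^{\mathfrak S_j}. \]
The global sections of $\mathcal E$ are $\Sym^j(U\oplus Uz)$. Its sections on
the affine chart $\Sym^j\mathbb A^1$ are $\Sym^j(U[z])$.

\begin{prop}\label{sheaf}
There is an $SL_2$-equivariant quotient $\mathcal E\to\mathcal H$ which induces
$\Sym^j(U[z])\to\Gamma_j$ on the affine chart, and
$\Sym^j(U\oplus Uz)\to T^{(j)\vee}$ on global sections.
\end{prop}

\begin{proof}
Let $\mathcal R$ be the derived direct image on $(\P^1)^j$ of the bundle
$\Theta^r\otimes(\ext^2G)^{\boxtimes j}$ on $\Bun\times(\P^1)^j$. It is a
perfect complex, and its formation commutes with tensoring by quasi-coherent
sheaves on $(\P^1)^j$. This is the finiteness argument of \cite{TW}, which we
recall. On the stratum of type $a$, the cocharacter $a$ acts with weight
$-r\sum a_i^2$ on $\Theta^r$, and with weights at most $2j\max a_i$ on the
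second factor. Its weights on the normal space, and on the dual of the Lie
algebra of the unipotent radical of the stabiliser, are negative. So only
finitely many strata, and finitely many graded pieces of their local
cohomology, contribute. Each of them contributes a perfect complex.

Define the complex
$\mathcal H=(\varpi_*(\mathcal R^\vee\otimes\O(1,\dots,1)))^{\mathfrak S_j}$.
Restriction to the trivial bundle gives a map $\mathcal E\to\mathcal H$. We
have $\mathcal K^\vee=R\Gamma(\P^1,\ext^2G(-3))[1]$. So the K\"unneth formula
and Serre duality on $(\P^1)^j$ give
\[ R\Gamma(\mathcal H)
   =R\Gamma\bigl(\Bun,\Theta^r\otimes\Sym^j(\mathcal K^\vee)\bigr)^\vee . \]
By Proposition \ref{higgs}, the cohomology in degree zero is $T^{(j)\vee}$.

On the affine chart, $\mathcal H$ is a complex of graded modules with finitely
generated cohomology. Its graded dual is
\[ \bigl(\mathcal R\otimes^L\C[z_1,\dots,z_j]^\vee\bigr)^{\mathfrak S_j}
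   =R\Gamma\bigl(\Bun,\Theta^r\otimes\Sym^j(U[z]^\vee)\bigr). \]
By Lemma \ref{laplace} this is $\Gamma_j^\vee$, in degree zero. The
$SL_2$-translates of the chart cover $\Sym^j\P^1$. So $\mathcal H$ is a sheaf
and a quotient of $\mathcal E$.
\end{proof}

\subsection{Comparison of the two sides}

Put $Q_n=P_n^\vee$. Restriction $R_n\to P_n$ and Proposition \ref{recip} give
a map
\[ SD:Q_n\to R'_n, \]
which sends evaluation at $A$ to $\Pf(A\otimes B)$. We write
$e_x:Q_n\to Q_{n+1}$ for the transpose of $\iota_x^*$. Then $SD$ commutes with
$e_x$.

\begin{prop}\label{limit}
The maps $q\mapsto\theta^rSD(q)/e_o^n$ induce an isomorphism
\[ \varinjlim(Q_n,e_o)\simeq H^0(\N_d^o,\Theta^r). \]
\end{prop}

\begin{proof}
Grade $P_n$ by the degree in $(A_1,A_2)$. Let $P^{(j)}$ be the inverse limit
of the parts of degree $j$ under $\iota_o^*$. Set $B_0=\omega$. Taking
derivatives of $\Pf(A\otimes B)$ at $B_1=B_2=0$ gives a map
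\begin{equation}\label{deriv}
\Sym^j(U\oplus Uz)\to P^{(j)}.
\end{equation}
By duality, we must show that it is onto and that its kernel is the
annihilator of $T^{(j)}$.

To $\sigma=(\sigma_n)\in P^{(j)}$ associate
\[ f_n(Z,S)=(\det S)^d\,\sigma_n(S^{-1},1,Z). \]
The function $\sigma_n/\Delta_0^d$ is a polynomial in traces of words in
$A_0^{-1}A_1$ and $A_0^{-1}A_2$, which here are $S$ and $SZ$. So $f_n$ is
regular on the first chart of $Y_n$. It has degree $j$ in $S$ and at most $j$
in $Z$, and it is unchanged by adding a block $(z,0)$. As a section of
$\O(d)$, it equals $\sigma_n(S',1,Z)$ on the second chart, so it is regular
there too. By Proposition \ref{local} it extends to $Y_n$. Hence $f$ is a
stable function, and it determines $\sigma$. Corollary \ref{stable} now gives
an injection $P^{(j)}\to\Gamma_j$.

Expand $\Pf(S^{-1}\otimes\omega+1\otimes B_1+Z\otimes B_2)$ in powers of
$B_1,B_2$. Wick's formula shows that the composite of \eqref{deriv} with this
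injection is the natural map to $\Gamma_j$, up to a nonzero constant. By
Proposition \ref{sheaf}, it factors as
\[ \Sym^j(U\oplus Uz)\twoheadrightarrow T^{(j)\vee}=H^0(\mathcal H)
   \to\Gamma_j. \]

Next we describe the symbol without choosing a coordinate on $\P^1$. Take
general vectors $u_1,\dots,u_j\in\C^2$, and consider the nets of size $j$
satisfying \eqref{rank} with $A_0=S^{-1}$ and
$(A_1,A_2)=\operatorname{diag}(u_a)$. Let $\mathcal F$ be the space of
functions on this family which are polynomial of type $(1,\dots,1)$ in $S$,
and rational and homogeneous of degree one in each $u_a$. The formula
$\gamma\mapsto\Phi(\gamma(u_1,\dots,u_j))$ maps $\mathcal E$ to the constant
sheaf $\mathcal F$. On each affine chart this is the symbol map. So Corollary
\ref{stable} and Lemma \ref{symbol} identify its image with $\mathcal H$. In
particular $\mathcal H$ is torsion free, and $H^0(\mathcal H)\to\Gamma_j$ is
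injective. This determines the kernel of \eqref{deriv}.

Finally let $\sigma\in P^{(j)}$. The component of type $(1,\dots,1)$ of
$\sigma_j/\Delta_0^d$ lies in $\mathcal F$, by invariance under the diagonal
torus of $GL_j$. For any choice of coordinate on $\P^1$, it is the symbol of
the stable function constructed above. So it is a section of
$\mathcal H\subset\mathcal F$ on every affine chart, hence a global section.
It therefore comes from some $\gamma\in\Sym^j(U\oplus Uz)$. The image of
$\gamma$ under \eqref{deriv} has the same symbol as $\sigma$, and equals
$\sigma$ by Lemma \ref{symbol}.
\end{proof}

\section{Strange duality for $Sp_{2r}$-bundles on the plane}

\begin{thm}[Symplectic strange duality on $\P^2$]\label{main}
Let $r,d\geq1$ and $n\geq0$. On $\M_n\times\N_d$, the bundle
$\mathcal L^d\boxtimes\Theta^r(n)$ has a section whose square is the canonical
section of $\det R\Gamma(E\otimes F)^{-1}$. It vanishes exactly where
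$H^0(E\otimes F)\neq0$, and it defines an isomorphism
\[ SD:H^0(\M_n,\mathcal L^d)^\vee\xrightarrow{\ \sim\ }
   H^0(\N_d,\Theta^r(n)). \]
The stack $\M_n$ may be replaced by $\Mb_n$. For $d\geq3$, the stack $\N_d$
may be replaced by its semistable locus.
\end{thm}

\begin{proof}
By $SL_3$-equivariance, Proposition \ref{limit} holds at every point $x$. The
open substacks $\N_d^x$ cover $\N_d$, so $SD(Q_n)\subset T_n\subset R'_n$. If
$n\leq2r+1$, then $SD:Q_n\to R'_n$ is bijective by Propositions \ref{recip}
and \ref{uhl}, and the isomorphism follows.

Let $n\geq2r+1$. By Proposition \ref{limit}, an element of the kernel of $SD$
is killed by a power of $e_o$. But $e_o$ is injective by Proposition
\ref{split}. So $SD$ is injective, and we regard $Q_m$ as a subspace of $T_m$
for all $m\geq n$.

Suppose that $\tau\in T_m$, and that $e_o\tau$ and $e_{o'}\tau$ lie in
$Q_{m+1}$. Apply the dual of the exact sequence of Proposition \ref{split} to
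$(e_{o'}\tau,-e_o\tau)$. It gives $q\in Q_m$ with $e_oq=e_o\tau$, so
$\tau\in Q_m$. Now take any $\tau\in T_n$. By Proposition \ref{limit}, both
$e_o^k\tau$ and $e_{o'}^k\tau$ lie in $Q_{n+k}$ for some $k$. Every monomial
of degree $2k$ in $e_o,e_{o'}$ then sends $\tau$ into $Q_{n+2k}$. Descending
induction on the degree of the monomial gives $\tau\in Q_n$. So $SD$ is onto.

The section corresponding to $SD$ is $\theta^r\Pf(A\otimes B)$ on
$\M_n\times\N_d^\theta$. There $R\Gamma(E\otimes F)$ is represented by the
matrix $A\otimes B$. The monad of $E$ gives
\[ \det R\Gamma(E\otimes F)^{-1}\simeq
   \mathcal L^{2d}\boxtimes\Theta^{2r}(2n), \]
because $\chi(F(\pm1))=\pm2d$ and because $F(1)-2F+F(-1)$ has determinant of
cohomology $\pi^*\O(2)$. So the square of our section and the canonical
section differ by an invertible function on $\M_n\times\N_d^\theta$. Both
factors have only constant functions, so the two sections agree up to a
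scalar. The last assertions follow from Propositions \ref{uhl} and
\ref{higgs}.
\end{proof}

\begin{cor}
Every section of $\mathcal L^d$ on $\Mb_n$ is the restriction of an invariant
of nets. The space of these sections is spanned by the Pfaffians of
$R\Gamma(E\otimes F)$, where $F$ runs over rank two bundles with canonical
determinant on smooth plane curves of degree $d$.
\end{cor}

\begin{proof}
The map $Q_n\to R'_n$ is injective, so $R_n\to P_n$ is onto. The bundles $F$
in question are dense in $\N_d$, so the evaluations at them span $T_n^\vee$.
\end{proof}

\begin{cor}
Let $d\geq3$ and $g=(d-1)(d-2)/2$. Then
\[ \sum_{n\geq0}\chi(\Mb_n,\mathcal L^d)\,t^n
   =\frac{p_{r,d}(t)}{(1-t)^{(d+1)(d+2)/2}}, \]
where $p_{r,d}$ is a polynomial with integer coefficients and
\[ p_{r,d}(1)=\Bigl(\frac{r+2}2\Bigr)^{g-1}\,
   \sum_{k=1}^{r+1}\Bigl(\sin\frac{k\pi}{r+2}\Bigr)^{2-2g}. \]
\end{cor}

\begin{proof}
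The higher cohomology of $\mathcal L^d$ vanishes. For $n\geq2r+1$ this is
Proposition \ref{split}. For smaller $n$, the variety $\Mb_n$ is a point or a
quotient of a projective space by a reductive group, and the vanishing is the
theorem of Hochster and Roberts \cite{HR}. So
$\chi(\Mb_n,\mathcal L^d)=\dim T_n$.

Let $\mathcal V$ be the direct image of $\Theta^r$ from the semistable locus
of $\N_d$ to $|\O_{\P^2}(d)|$. Then $T_n=H^0(\mathcal V(n))$. On $\N_d^x$ the
map $\pi$ is the Hitchin map for the pairs $(G,\varphi)$, which is proper on
their moduli space \cite[\S2.8]{Sch}. So $\mathcal V$ is coherent and torsion
free. Its rank is the number of level $r$ theta functions for rank two bundles
with canonical determinant in genus $g$, which is the stated Verlinde number.
\end{proof}

\begin{rem}
For $r=1$ we get $p_{1,d}(1)=2^g$. The generating series of rank two
$K$-theoretic Donaldson invariants of $\P^2$ were computed by G\"ottsche
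\cite{Got} for $d\leq11$.
\end{rem}

\end{document}
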